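\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bX}{\mathbf X}
\newcommand{\XX}{\mathbb X}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\clock}{\mathfrak a}

\title[Reflected rough equations]{Backward flows, reflected rough equations,\\ and almost sure well-posedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

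\begin{document}

\begin{abstract}
We prove that reflected rough differential equations are well posed along
almost every path of a continuous semimartingale, in particular along the
Brownian rough path. This holds in every dimension, for normal reflection in
Saisho's domains and for oblique reflection in orthants. Uniqueness holds among
all solutions, adapted or not, and the solution map is H\"older continuous at
almost every driver. H\"older regularity of the driver cannot replace
randomness: in a convex planar domain, uniqueness can fail for a driver that is
H\"older continuous of every order below one.

The method adapts the pathwise Alekseev--Gr\"obner calculus of Dause, Friz,
Jentzen \& Song (2026), together with ideas of Davie (2008) and Shaposhnikov
(2016).
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1961, A.~V.~Skorokhod \cite{Sko61} constructed reflected diffusions by
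solving a deterministic problem for continuous paths, now called the
\emph{Skorokhod problem}. Its multidimensional theory was developed in
\cite{Tan79,LS84,Sai87} for normal reflection and in \cite{HR81,DI91} for
oblique reflection. It gives strong existence and pathwise uniqueness for
reflected stochastic differential equations (SDEs), which describe queueing
networks, constrained particle systems and Neumann problems.

\medskip

Rough path theory \cite{Lyo98} makes the other ingredient of such equations,
the stochastic integral, deterministic as well. One would therefore like to solve
\begin{equation}\label{eq:main}
 dY_t=\sigma(Y_t)\,d\bX_t+dK_t,\qquad Y_t\in\overline D\subset\R^d,
\end{equation}
for one rough path $\bX$ at a time. Here $K$ is the reflection term, of bounded
variation, that keeps $Y$ in the domain. Aida \cite{Aid15,Aid24} proved existence
in general domains. Uniqueness is known on the half-line \cite{DGHT19} and, in
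the Young regime, in orthants \cite{FS15}. Gassiat \cite{Gas21} showed that it
fails in a half-plane for sufficiently rough drivers, including fractional
Brownian motion with Hurst index below $1/2$. For his particular equation
Brownian motion is the borderline case, and uniqueness holds there. To our
knowledge, two questions have remained open.
\begin{itemize}
\item[(Q1)] For $d\ge2$ and general $\sigma$, is \eqref{eq:main} uniquely
solvable for almost every Brownian rough path?
\item[(Q2)] In a general convex domain, does Young regularity of the driver
imply uniqueness?
\end{itemize}
Pathwise uniqueness in It\^o's sense does not answer (Q1), because it only
compares adapted solutions. Solutions obtained by approximating the noise are
not known in advance to be adapted. Thus (Q1) is the obstacle to proving limit
theorems for reflected equations by rough path methods. We show that the answer
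to (Q1) is yes and the answer to (Q2) is no.

\subsection{A pathwise Alekseev--Gr\"obner inequality (Section \ref{sec:det})}
Dause, Friz, Jentzen and Song \cite{DFJS26} compare an arbitrary controlled path
$Y$ with a rough flow by evaluating the \emph{backward flow} along $Y$. The
comparison is pathwise, so it does not matter that the backward flow anticipates.
We use the same comparison for \eqref{eq:main}. Here no flow is available in
advance, and reflected flows are in general not differentiable. We therefore use
the backward flows $F_{j,k}$ of a discrete scheme with one-step maps $\psi_i$, and
keep the identity in its telescoped form
\begin{equation}\label{eq:introAG}
 Y_{\tau_k}-F_{j,k}(Y_{\tau_j})=\sum_{i=j}^{k-1}
 \Big[F_{i+1,k}(Y_{\tau_{i+1}})-F_{i+1,k}\big(\psi_i(Y_{\tau_i})\big)\Big].
\end{equation}
For a Brownian driver and step $h$, the uniform estimate for the one-step error
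is about $h^{3/4}$, which is not summable. We bound the error instead through the
reflection term of $Y$ itself, whose variation is additive
(Lemma \ref{lem:AG}). This gives a deterministic criterion for well-posedness,
Theorem \ref{thm:det}.

\subsection{Well-posedness along semimartingales (Section \ref{sec:stoch})}
It\^o calculus, applied only to the scheme, verifies the criterion. Our main
result, Theorem \ref{thm:main}, concerns the lift $\bX$ of any continuous
semimartingale. Outside one null set, \eqref{eq:main} has exactly one solution
for every initial time and point, and
\[
 \sup_t|Y_t-\tilde Y_t|\le C\big(|x-\tilde x|+\rho(\bX,\tilde\bX)\big)^{\gamma}.
\]
Here $\tilde\bX$ is \emph{any} rough path in a bounded set of $p$-variation,
$\tilde Y$ is \emph{any} of its solutions, and $\rho$ is the uniform distance. No
ellipticity is assumed, and the boundary may have corners.

\subsection{Limit theorems (Section \ref{sec:app})}
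The solution agrees with that of the reflected SDE. Every limit theorem for the
noise at the level of rough paths now transfers to the reflected equation
(Corollary \ref{cor:limit}). This covers anticipating Wong--Zakai approximations
and the homogenization of constrained systems driven by deterministic chaos.

\subsection{Non-uniqueness in the Young regime (Section \ref{sec:counter})}
Theorem \ref{thm:counter} gives a convex planar domain and a linear equation with
two solutions, for a driver that is H\"older continuous of every order below one.
Hence Theorem \ref{thm:main} is not a consequence of the regularity of Brownian
paths.

\subsection{Comments and supplementary material (Section \ref{sec:comments} and
Appendix \ref{app:apriori})}
We close with a comparison with earlier work and the limitations of our results.
The appendix proves the a priori estimates.

\section{Notation}

\subsection{Rough paths}
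Fix $T>0$ and $p\in(2,3)$, and write $X_{s,t}=X_t-X_s$. A \emph{rough path} is a
continuous pair $\bX=(X,\XX)$ over $\R^m$ that satisfies Chen's relation
$\XX_{s,t}=\XX_{s,u}+\XX_{u,t}+X_{s,u}\otimes X_{u,t}$ and $\omega_p(0,T)<\infty$,
where
\[
 \omega_p(s,t)=\sup_{\pi}\sum_{[u,v]\in\pi}\big(|X_{u,v}|^p+|\XX_{u,v}|^{p/2}\big)
\]
and $\pi$ runs over the partitions of $[s,t]$. It need not be geometric. The
function $\omega_p$ is a \emph{control}: it is continuous, superadditive and zero
on the diagonal \cite{FV10}. For an interval $I$ put
$\osc(I)=\sup_{[u,v]\subset I}|X_{u,v}|\vee|\XX_{u,v}|^{1/2}$. Then
\begin{equation}\label{eq:interp}
 \omega_{p'}(I)\le\osc(I)^{p'-p}\,\omega_p(I),\qquad p'>p.
\end{equation}
Objects attached to a second rough path $\tilde\bX$ carry a tilde, and
\[
 \rho(\bX,\tilde\bX)=\sup_{s\le t}\big(|X_{s,t}-\tilde X_{s,t}|+|\XX_{s,t}-\tilde\XX_{s,t}|\big).
\]

\subsection{Coefficients}
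The map $\sigma\colon\R^d\to\mathcal L(\R^m;\R^d)$ is bounded and has a bounded
Lipschitz derivative. We set $\sigma_2(y)(a\otimes b)=D\sigma(y)[\sigma(y)a]\,b$,
which is bounded and Lipschitz in $y$. A drift is included by taking time as a
component of $X$. Constants may depend on $\sigma$, $p$ and the reflection without
mention. The closed ball of radius $R$ about the origin is $B_R$.

\subsection{Reflection}
Let $w$ be a continuous path starting in $\overline D$. A continuous pair $(Y,K)$
solves the \emph{Skorokhod problem} for $w$ if $Y=w+K$ stays in $\overline D$, the
path $K$ starts at $0$ and has bounded variation, and $K$ acts in one of the
following two ways. We write $\kappa(s,t)$ for the variation of $K$ on $[s,t]$
and $d\kappa$ for the corresponding measure.

\smallskip\noindent
\textbf{(N) Normal reflection.} For $x\in\partial D$, let $\mathcal N_x$ be the
set of unit vectors $n$ such that the open ball of radius $r$ about $x-rn$ misses
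$D$ for some $r>0$. We require that $d\kappa$ is carried by $\{t:Y_t\in\partial D\}$
and that $dK_t=n_t\,d\kappa$ with $n_t\in\mathcal N_{Y_t}$. The domain satisfies
Saisho's conditions:
\begin{itemize}
\item[(A)] each $\mathcal N_x$ is nonempty, and there is $r_0>0$ such that
$(x-y)\cdot n\le|x-y|^2/(2r_0)$ for all $x\in\partial D$, $n\in\mathcal N_x$ and
$y\in\overline D$;
\item[(B)] there are $\delta_0,\beta>0$ such that, for each $x\in\partial D$, some
unit vector $l$ satisfies $l\cdot n\ge1/\beta$ for all $n\in\mathcal N_y$ with
$y\in\partial D$, $|y-x|<\delta_0$.
\end{itemize}
All bounded convex domains and all bounded $C^2$ domains qualify. By
\cite[Theorem 4.1]{Sai87}, the Skorokhod problem has a unique solution, which
depends continuously on $w$ in the uniform norm. By (A), any two solutions satisfy
\begin{equation}\label{eq:mono}
 2(Y-Y')\cdot(dK-dK')\le r_0^{-1}|Y-Y'|^2\,(d\kappa+d\kappa').
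\end{equation}

\noindent
\textbf{(O) Oblique reflection.} Here $\overline D=[0,\infty)^d$ and
$K=(\mathrm{Id}-Q)L$. Each $L^i$ is nondecreasing and increases only when $Y^i=0$.
The matrix $Q$ has zero diagonal, and $(|Q_{ij}|)$ has spectral radius below one.
There is a unique solution, and $w\mapsto(Y,L)$ is Lipschitz in the uniform norm,
with a constant independent of the time interval \cite{HR81,DI91}.

\subsection{Semimartingales}
We work on a filtered probability space satisfying the usual conditions. A
\emph{semimartingale rough path} is a pair
\begin{equation}\label{eq:lift}
 X=M+V,\qquad \XX_{s,t}=\int_s^tX_{s,r}\otimes dX_r+\Gamma_{s,t}.
\end{equation}
Here $M$ is a continuous local martingale, $V$ and $\Gamma$ are continuous adapted
processes of bounded variation, and the integral is It\^o's. It is almost surely a
rough path for every $p>2$ \cite[Chapter 14]{FV10}. The choice $\Gamma=0$ gives the
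It\^o lift and $\Gamma=\frac12\langle M\rangle$ the Stratonovich lift.

\section{Reflected rough equations and their backward flows}\label{sec:det}

This section is deterministic. We use solutions in the sense of Davie
\cite{Dav08}, as is done for reflected equations in \cite{DGHT19}.

\begin{definition}\label{def:sol}
A continuous pair $(Y,K)$ on $[s_0,T]$ is a \emph{solution} of \eqref{eq:main} from
$(s_0,x)$ if $Y_{s_0}=x$, the pair solves the Skorokhod problem for $w:=Y-K$, and
the remainder
\begin{equation}\label{eq:rem}
 R_{s,t}:=w_{s,t}-\sigma(Y_s)X_{s,t}-\sigma_2(Y_s)\XX_{s,t}
\end{equation}
satisfies $|R_{s,t}|\le\varpi(s,t)^\theta$ for some control $\varpi$ and some
$\theta>1$.
\end{definition}

The definition does not involve $p$. Sums of $R$ over fine partitions tend to
zero, so $Y$ determines $w$ and hence $K$. If $X$ has bounded variation and
carries its canonical lift, the classical solution is a solution in this sense,
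with $\theta=2$.

\begin{definition}\label{def:scheme}
Let $\pi=(0=\tau_0\le\dots\le\tau_N=T)$ have cells $I_i=[\tau_i,\tau_{i+1}]$. For
$y\in\overline D$, solve the Skorokhod problem on $I_i$ for
\begin{equation}\label{eq:frozen}
 r\longmapsto y+\sigma(y)X_{\tau_i,r}+\sigma_2(y)\XX_{\tau_i,r},
\end{equation}
and let $\psi_i(y)$ be the terminal value. The \emph{backward flows} of $\pi$ are
the continuous maps
\[
 F_{k,k}=\mathrm{id},\qquad F_{j,k}=F_{j+1,k}\circ\psi_j\quad(j<k).
\]
Concatenating the solutions on successive cells, starting from $x$ at time
$\tau_j$, gives a continuous pair $(Y,K)$ with $Y_{\tau_k}=F_{j,k}(x)$. We call it
the \emph{scheme} from $(\tau_j,x)$.
\end{definition}

We first record two local estimates for the Skorokhod problem. Their proof
follows Tanaka and Saisho. What matters later is that \eqref{eq:sk2} involves the
reflection term of only one of the two solutions.

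\begin{lemma}\label{lem:sk}
There are $c_0,C>0$ with the following property. Let $(Y,K)$ and $(Y',K')$ solve
the Skorokhod problem on $[s,t]$ for $w$ and $w'$. Assume that $w_s=w'_s$ and
$|w_{s,r}|,|w'_{s,r}|\le c_0$ for $r\in[s,t]$. Then, with $e=\sup_r|w_r-w'_r|$,
\begin{align}
 \kappa(s,t)+\sup_r|Y_{s,r}|&\le C\sup_r|w_{s,r}|,\label{eq:sk1}\\
 \sup_r|Y_r-Y'_r|&\le C\big(e+\sqrt{e\,\kappa(s,t)}\big).\label{eq:sk2}
\end{align}
\end{lemma}

\begin{proof}
In case (O) both claims follow from the Lipschitz property. For \eqref{eq:sk1},
compare with a constant path and use that $L$ is monotone.

Consider case (N). Write $\kappa,\kappa'$ for the variations on $[s,t]$, and put
$\delta=\sup|Y-Y'|$ and $J=K-K'$. Since $J=(Y-Y')-(w-w')$, \eqref{eq:mono} gives
\[
 |J_r|^2=2\int_s^rJ\cdot dJ\le(\delta^2/r_0+2e)(\kappa+\kappa').
\]
As $\delta^2\le2e^2+2\sup|J|^2$, we obtain
\begin{equation}\label{eq:tanaka}
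 \delta^2\le4e^2+8e(\kappa+\kappa')\qquad\text{if }\kappa+\kappa'\le r_0/4.
\end{equation}
Also, by (B),
\begin{equation}\label{eq:cone}
 \kappa\le\beta|K_{s,t}|\qquad\text{if }\sup_r|Y_{s,r}|\le\delta_0/4.
\end{equation}

First take $w'\equiv w_s$, so that $K'=0$. As long as $\kappa\le r_0/8$ and
$\delta\le\delta_0/4$, we have $\kappa\le\beta(\delta+e)$ and
$\delta^2\le4e^2+8e\kappa$. Hence $\delta+\kappa\le Ce$. If $c_0$ is small, the two
thresholds are therefore never reached, by continuity in $t$. This proves
\eqref{eq:sk1}.

For general $w'$, both solutions stay below these thresholds. Then \eqref{eq:cone}
for $Y'$ gives
\[
 \kappa'\le\beta|K'_{s,t}|\le\beta(\kappa+\delta+e).
\]
Inserting this into \eqref{eq:tanaka} and solving for $\delta$ gives
\eqref{eq:sk2}.
\end{proof}

The next lemma collects a priori bounds and existence. Results of this kind are
due to Aida \cite{Aid15,Aid24}. Since we need them for every solution and for the
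scheme, we give a proof in Appendix \ref{app:apriori}.

\begin{lemma}\label{lem:apriori}
There are $c_1\in(0,1)$ and $C$ such that the following holds. Let $(Y,K)$ be a
solution or a scheme from $(s_0,x)$. For a scheme, let $s$ be a partition point.
\begin{enumerate}
\item If $\omega_p(s,t)\le c_1$, then $\sup_{r\in[s,t]}|w_{s,r}|\le c_0$ and
\begin{align}
 |R_{s,t}|&\le C\big(\omega_p(s,t)^{3/p}+\omega_p(s,t)^{1/p}\kappa(s,t)\big),\label{eq:ap1}\\
 \kappa(s,t)+\sup_{r\in[s,t]}|Y_{s,r}|&\le C\omega_p(s,t)^{1/p}.\label{eq:ap2}
\end{align}
\item We have $\kappa(s_0,T)+\sup_t|Y_t-x|\le C(1+\omega_p(0,T))$. For a scheme we
assume here that $\omega_p(I_i)\le c_1$ for every cell.
\item Every sequence of schemes from $(s_0,x)$ with mesh tending to zero has a
subsequence that converges uniformly to a solution.
\end{enumerate}
\end{lemma}

We can now compare a solution for one rough path with the backward flows of
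another. Given $\bX$, $\pi$ and a solution $(\tilde Y,\tilde K)$ for $\tilde\bX$,
define on each cell in its time domain
\[
 \delta_i=|\tilde Y_{\tau_{i+1}}-\psi_i(\tilde Y_{\tau_i})|,\qquad
 e_i=\sup_{r\in I_i}\big|\tilde w_{\tau_i,r}-\sigma(\tilde Y_{\tau_i})X_{\tau_i,r}
 -\sigma_2(\tilde Y_{\tau_i})\XX_{\tau_i,r}\big|.
\]

\begin{lemma}[Alekseev--Gr\"obner inequality]\label{lem:AG}
Let $\tilde Y$ be defined on $[\tau_j,T]$, and let $\nu\in(0,1]$. Suppose that, on
every cell, the increments of $\tilde w$ and of \eqref{eq:frozen} from the left
endpoint are at most $c_0$. Suppose also that all $F_{i,k}$ are $\nu$-H\"older with
constant $H$ on a set containing the points $\tilde Y_{\tau_i}$ and
$\psi_i(\tilde Y_{\tau_i})$. Then, with $E=\sum_{i\ge j}e_i$,
\[
 \max_{k\ge j}|\tilde Y_{\tau_k}-F_{j,k}(\tilde Y_{\tau_j})|
 \le CHN^{1-\nu}\Big(E+\sqrt{E\,\tilde\kappa(\tau_j,T)}\Big)^{\nu}.
\]
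\end{lemma}

\begin{proof}
Since $F_{i,k}=F_{i+1,k}\circ\psi_i$, the telescoping identity \eqref{eq:introAG}
holds for $\tilde Y$. The left-hand side is therefore at most
$H\sum_i\delta_i^\nu\le HN^{1-\nu}(\sum_i\delta_i)^\nu$. By \eqref{eq:sk2},
$\delta_i\le C(e_i+\sqrt{e_i\tilde\kappa(I_i)})$. Sum over $i$, and use the
Cauchy--Schwarz inequality and the additivity of $\tilde\kappa$.
\end{proof}

\begin{definition}\label{def:regular}
A rough path $\bX$ is \emph{regular} for $\sigma$ and the given reflection if there
are partitions $\pi^N$ with $N$ cells, $N\ge1$, such that for every
$\eps\in(0,1/2)$, every $R>0$ and all sufficiently large $N$:
\begin{enumerate}
\item[(a)] $\osc(I_i)\le N^{-1/2+\eps}$ for every cell;
\item[(b)] $|F_{j,k}(x)-F_{j,k}(y)|\le N^\eps|x-y|^{1-\eps}$ for all $j\le k$ and
$x,y\in\overline D\cap B_R$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:det}
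Let $\bX$ be regular, and put $\gamma=(3-p)/14$. Then \eqref{eq:main} has exactly
one solution from every $(s,x)\in[0,T)\times\overline D$. Moreover, for every $R$
there is $C=C(\bX,R)$ such that
\begin{equation}\label{eq:stab}
 \sup_{t\in[s,T]}|Y_t-\tilde Y_t|\le C\big(|x-\tilde x|+\rho(\bX,\tilde\bX)\big)^\gamma .
\end{equation}
Here $s\in[0,T)$ and $x,\tilde x\in\overline D\cap B_R$ are arbitrary, $Y$ is the
solution for $\bX$ from $(s,x)$, and $\tilde Y$ is any solution from $(s,\tilde x)$
for any rough path $\tilde\bX$ with $\tilde\omega_p(0,T)\le R$.
\end{theorem}

\begin{proof}
Existence is Lemma \ref{lem:apriori}(3). We prove \eqref{eq:stab} for an arbitrary
solution $Y$, which also gives uniqueness. We may assume $\omega_p(0,T)\le R$. By
Lemma \ref{lem:apriori}(2), the paths $Y,\tilde Y$ stay in a ball depending only on
$R$, and the variations of $K,\tilde K$ are bounded in terms of $R$.

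At $a=(3-p)/6$ we have $a/(2+2a)=(3-p)/(18-2p)>\gamma$. We can therefore choose
$a>0$, $p'\in(p,3)$ and $\eps>0$ such that
\begin{equation}\label{eq:exponents}
 \big(\tfrac12-\eps\big)\big(1-\tfrac p{p'}\big)\ge a,\qquad
 (1-\eps)\tfrac a2-2\eps\ge\gamma(1+a).
\end{equation}
Put $\Delta=|x-\tilde x|+\rho(\bX,\tilde\bX)$. Let $N\ge N_0(\bX,R)$ be large, and
suppose that $\Delta\le N^{-1-a}$. We use the partition $\pi^N$ and let $\tau_j$ be
its first point in $[s,T]$.

By (a), the oscillation of $\tilde\bX$ on each cell is at most
$N^{-1/2+\eps}+\sqrt\Delta\le2N^{-1/2+\eps}$. So \eqref{eq:interp} and
\eqref{eq:exponents} give
\begin{equation}\label{eq:cells}
 \sum_i\tilde\omega_{p'}(I_i)\le CN^{-ap'},
\end{equation}
and the same holds for $\bX$. For large $N$, Lemma \ref{lem:apriori}(1) with
exponent $p'$ thus applies on every cell, to both solutions and to
\eqref{eq:frozen}. In particular, $Y$ and $\tilde Y$ move by at most $CN^{-a}$
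within a cell, and all one-step images lie in a fixed ball. By \eqref{eq:ap1},
\[
 e_i\le C\big(\tilde\omega_{p'}(I_i)+N^{-a}\tilde\kappa(I_i)+\Delta\big),
 \qquad\text{so}\qquad E\le C(N^{-a}+N\Delta)\le CN^{-a}.
\]
By (b), Lemma \ref{lem:AG} applies with $H=N^\eps$ and $\nu=1-\eps$. It yields
\[
 \max_{k\ge j}|\tilde Y_{\tau_k}-F_{j,k}(\tilde Y_{\tau_j})|
 \le CN^{2\eps-(1-\eps)a/2}\le CN^{-\gamma(1+a)}.
\]
The same bound holds for $Y$, by taking $\tilde\bX=\bX$. Moreover
$|Y_{\tau_j}-\tilde Y_{\tau_j}|\le CN^{-a}$, so (b) gives
\[
 |F_{j,k}(Y_{\tau_j})-F_{j,k}(\tilde Y_{\tau_j})|\le CN^{\eps-(1-\eps)a}\le CN^{-\gamma(1+a)}.
\]
Adding the movement within a cell, we find $\sup_t|Y_t-\tilde Y_t|\le CN^{-\gamma(1+a)}$.

If $\Delta=0$, let $N\to\infty$. Otherwise take
$N=\lfloor\Delta^{-1/(1+a)}\rfloor$. If this number is below $N_0$, then $\Delta$ is
bounded below, and \eqref{eq:stab} follows from the boundedness of $Y$ and
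$\tilde Y$.
\end{proof}

\section{Well-posedness along semimartingales}\label{sec:stoch}

Let $\bX$ be as in \eqref{eq:lift}. We measure time by the continuous, strictly
increasing clock
\[
 \clock_t=t+\operatorname{tr}\langle M\rangle_t+|V|_{1\text{-var};[0,t]}+|\Gamma|_{1\text{-var};[0,t]}.
\]
Suppose first that $\clock_T\le L$ for a constant $L$. Define the stopping times
\[
 T_r=\inf\{t:\clock_t\ge r\}\wedge T,\qquad \tau_i=T_{iL/N}\quad(0\le i\le N).
\]
They form a partition $\pi^N$ of mesh at most $L/N$. For $R>0$ consider the event
\[
 G_{N,R}=\big\{\omega_p(0,T)\le R,\ \ \omega_p(I_i)\le c_1\text{ for all }i\big\}.
\]

\begin{proposition}\label{prop:moment}
For $q\ge4$ there is $C=C(q,L,R)$ such that, for all $N$, all $j$ and all
$x,y\in\overline D$,
\[
 \E\Big[\mathbf 1_{G_{N,R}}\max_{k\ge j}|F_{j,k}(x)-F_{j,k}(y)|^q\Big]\le C|x-y|^q.
\]
\end{proposition}

\begin{proof}
Let $(Y,K)$ and $(Y',K')$ be the schemes from $(\tau_j,x)$ and $(\tau_j,y)$, and put
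$Z=Y-Y'$. They are adapted, because the Skorokhod map is continuous and
non-anticipating. On the cell $I_i$ we have
\[
 dw_t=\sigma(Y_{\tau_i})\,dX_t+\sigma_2(Y_{\tau_i})\big(X_{\tau_i,t}\otimes dX_t+d\Gamma_t\big),
\]
and likewise for $w'$.

By Lemma \ref{lem:apriori}(2) there is a constant $\Lambda=\Lambda(R)$ such that
$\kappa(\tau_j,T)+\kappa'(\tau_j,T)<\Lambda$ on $G_{N,R}$. Let $\zeta$ be the first
time $t\ge\tau_j$ at which either $\kappa(\tau_j,t)+\kappa'(\tau_j,t)=\Lambda$, or
$|X_{\tau_i,t}|=1$ with $t\in I_i$. If there is no such time, put $\zeta=T$. On
$G_{N,R}$ we have $\zeta=T$. Write
\[
 Z_t^*=\sup_{\tau_j\le u\le t\vee\tau_j}|Z_{u\wedge\zeta}|.
\]
Up to time $\zeta$, the process $w-w'$ is an integral against $X$ and $\Gamma$. Its
integrands are bounded by a constant, and also by $CZ^*_t$. In particular $Z_T^*$
has all moments.

In case (N), apply It\^o's formula to
$\exp\big(-[\kappa(\tau_j,t)+\kappa'(\tau_j,t)]/r_0\big)|Z_t|^2$. By \eqref{eq:mono},
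the terms containing the reflections have a nonpositive sum. Up to time $\zeta$ the
exponential lies in $[e^{-\Lambda/r_0},1]$. Hence
\[
 (Z_t^*)^2\le C\Big(|x-y|^2+\sup_{u\le t}|\mathcal M_u|+\int_0^t(Z^*_u)^2\,d\clock_u\Big),
\]
where $\mathcal M$ is a continuous local martingale with $\mathcal M_0=0$ and
$d\langle\mathcal M\rangle\le C(Z^*)^4d\clock$. Put $f(r)=\E(Z^*_{T_r})^q$. The
Burkholder--Davis--Gundy (BDG) and H\"older inequalities, with the change of
variable $r=\clock_u$, give
\begin{equation}\label{eq:gronwall}
 f(r)\le C|x-y|^q+C\int_0^rf(u)\,du,\qquad 0\le r\le L.
\end{equation}
In case (O), the Lipschitz property bounds $Z_t^*$ by a constant times the running
supremum of $|w-w'|$ up to $t\wedge\zeta$. The BDG inequality then gives
\eqref{eq:gronwall} directly. Gronwall's lemma concludes the proof in both cases.
\end{proof}

We now drop the bound on the clock and state our main result.

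\begin{theorem}\label{thm:main}
Let $\bX$ be a semimartingale rough path, and let the reflection be of type (N) or
(O). Then $\bX$ is almost surely regular. Consequently, outside a single null set,
\eqref{eq:main} has exactly one solution from every
$(s,x)\in[0,T)\times\overline D$, and the stability estimate \eqref{eq:stab} holds.
\end{theorem}

\begin{proof}
Stop $X$ and $\Gamma$ when the clock reaches an integer $n$. The clock of the
stopped pair is at most $n+T$, and the rough path is unchanged on $\{\clock_T<n\}$.
So we may assume $\clock_T\le L$ and use the partitions $\pi^N$ above. It suffices
to verify Definition \ref{def:regular} almost surely for each rational $\eps$ and
each integer $R$.

The clock increases by at most $L/N$ on a cell. For every $q$, the BDG inequality
gives
\[
 \Big\|\sup_{t\in I_i}|X_{\tau_i,t}|\Big\|_{L^q}\le CN^{-1/2},\qquad
 \Big\|\sup_{t\in I_i}|\XX_{\tau_i,t}|\Big\|_{L^q}\le CN^{-1}.
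\]
By Chen's relation, $\|\osc(I_i)\|_{L^q}\le CN^{-1/2}$. Thus (a) fails with
probability at most $CN^{1-q\eps}$, which is summable for large $q$.

For (b) we use Kolmogorov's criterion in the following form. Let $\xi$ be a
continuous Banach-valued random field on a bounded subset of $\R^d$, with
$\|\xi(x)-\xi(y)\|_{L^q}\le C|x-y|$ and $q>d/\eps$. Then its $(1-\eps)$-H\"older
seminorm has $L^q$ norm at most $C'$, where $C'$ depends only on $C,q,\eps,d$ and
the diameter of the set. The usual chaining proof applies, since it only needs
$r$-nets of size $O(r^{-d})$.

Fix an integer $R'$. Apply this to the field
$x\mapsto\mathbf 1_{G_{N,R'}}(F_{j,k}(x))_{k\ge j}$ on $\overline D\cap B_R$, with
the maximum norm in $k$. By Proposition \ref{prop:moment} and a union bound over $j$,
\[
 \mathbb P\big(G_{N,R'}\text{ holds and (b) fails}\big)\le CN^{1-q\eps}.
\]
This is again summable for large $q$. On $\{\omega_p(0,T)\le R'\}$, the event
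$G_{N,R'}$ holds for all large $N$, because $\omega_p$ is continuous and the mesh
tends to zero. The Borel--Cantelli lemma, and then $R'\to\infty$, give (b) almost
surely for all large $N$. Theorem \ref{thm:det} gives the remaining claims.
\end{proof}

\section{Applications to stochastic analysis}\label{sec:app}

Let $\bX$ be a semimartingale rough path, and write $\phi_{s,t}(x)$ for the value at
time $t$ of the solution from $(s,x)$.

\begin{corollary}\label{cor:sde}
Almost surely, $\phi_{t,u}\circ\phi_{s,t}=\phi_{s,u}$ for all $s\le t\le u$. For
$x\in\overline D$, the process $Y=\phi_{0,\cdot}(x)$ is adapted and solves the
reflected It\^o equation
\begin{equation}\label{eq:sde}
 dY_t=\sigma(Y_t)\,dX_t+\sigma_2(Y_t)\,d\Gamma_t+dK_t.
\end{equation}
For the Stratonovich lift this is $dY=\sigma(Y)\circ dX+dK$.
\end{corollary}

\begin{proof}
Restrictions of solutions are solutions, so the flow property follows from
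uniqueness. Take deterministic partitions with mesh tending to zero. By Lemma
\ref{lem:apriori}(3) and uniqueness, their schemes converge almost surely to
$(Y,K)$. Hence $(Y,K)$ is adapted.

Now sum \eqref{eq:rem} over these partitions. The sums of $R$ tend to zero. The sums
of $\sigma(Y_u)X_{u,v}$ and $\sigma_2(Y_u)\Gamma_{u,v}$ converge in probability to
the two integrals in \eqref{eq:sde}. The sums of
$\sigma_2(Y_u)\int_u^vX_{u,r}\otimes dX_r$ tend to zero in probability, by dominated
convergence for stochastic integrals. The last claim is It\^o's formula for
$\sigma(Y)$.
\end{proof}

Since the null set does not depend on $x$, the equation with an arbitrary,
possibly anticipating, random initial value $\xi$ has the unique solution
$\phi_{0,\cdot}(\xi)$.

\begin{corollary}\label{cor:limit}
Let $\bX^n$ be random rough paths such that the variables $\omega_p^n(0,T)$ are
tight. Let $x_n\to x$ in $\overline D$, and let $Y^n$ be any measurable choice of
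solutions for $\bX^n$ from $(0,x_n)$. If $\bX^n\to\bX$ in the metric $\rho$, in
probability or in law, then $Y^n\to Y=\phi_{0,\cdot}(x)$ uniformly, in the same
sense.
\end{corollary}

\begin{proof}
For large $R$, on the event $\{\omega_p^n(0,T)\le R\}$, Theorem \ref{thm:main} gives
\[
 \sup_t|Y^n_t-Y_t|\le C(\bX,R)\big(|x_n-x|+\rho(\bX^n,\bX)\big)^\gamma.
\]
With tightness, this proves the claim for convergence in probability. For
convergence in law, use the Skorokhod representation and transfer theorems
\cite{Kal02}. They provide, on an extension of the space carrying $\bX$, copies of
$(\bX^n,Y^n)$ with $\rho(\bX^n,\bX)\to0$ almost surely. The first case applies to
these copies.
\end{proof}

The approximations need not be adapted, Markovian or mixing. For instance,
two-sided mollifications of Brownian motion converge to its Stratonovich lift in
$p$-variation \cite[Chapter 15]{FV10}, so the corollary applies to them.

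\begin{example}[Deterministic homogenization with constraints]
Let $(g_t)$ be a flow preserving a probability measure, and let $v$ be a centred
$\R^m$-valued observable. Put $X^\eps_t=\eps\int_0^{t/\eps^2}v\circ g_r\,dr$. Suppose
that the canonical lifts have tight $p$-variation and converge in law to
$\big(W,\int W_{s,r}\otimes dW_r+(t-s)\Gamma_0\big)$. Here $W$ is a Brownian motion
with some covariance and $\Gamma_0$ is a constant matrix. Kelly and Melbourne
\cite{KM16} establish such convergence for Axiom~A flows and for large classes of
nonuniformly hyperbolic flows.

Append time as a component of the driver, and let $b$ be as regular as $\sigma$.
Corollaries \ref{cor:sde} and \ref{cor:limit} show that the solutions of
\[
 dY^\eps_t=b(Y^\eps_t)\,dt+\eps^{-1}\sigma(Y^\eps_t)\,v\circ g_{t/\eps^2}\,dt+dK^\eps_t
\]
converge in law to the reflected diffusion
$dY=(b+\sigma_2\Gamma_0)(Y)\,dt+\sigma(Y)\,dW+dK$. Thus the drift correction is the
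same as without reflection, and no additional boundary term appears.
\end{example}

\section{Non-uniqueness in the Young regime}\label{sec:counter}

Let $\mathsf S(y_1,y_2)=(y_2,0)$. We consider, with normal reflection,
\begin{equation}\label{eq:counter}
 dY_t=\mathsf SY_t\,d\lambda_t+dg_t+dK_t,\qquad Y_0=0.
\end{equation}
The second component of $Y$ has bounded variation whenever $g$ does, so the integral
is of Riemann--Stieltjes type. If $D$ is convex and $\lambda$ has bounded variation,
uniqueness follows from Gronwall's lemma.

\begin{theorem}\label{thm:counter}
There are a convex domain $D\subset\R^2$ satisfying (A) and (B), a Lipschitz path
$g$ in $\R^2$, and a real path $\lambda$ that is $\alpha$-H\"older for every
$\alpha<1$, such that \eqref{eq:counter} has two distinct solutions.
\end{theorem}

\begin{proof}
We construct solutions $Y$ and $Y'=Y+Z$. Pushing both against many nearly parallel
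edges rotates $Z$ with almost no loss of length. Shearing in opposite directions
before and after such a rotation then produces a gain of first order in the size
of the shear.

\emph{Step 1: the domain.} For $i\ge4$ put
\[
 \varphi_i=\frac1{\log i},\qquad \ell_i=i^{-10},\qquad
 u_i=(\cos\varphi_i,\sin\varphi_i),\qquad v_i=\sum_{k\ge i}\ell_ku_k .
\]
Let $E_i$ be the segment $[v_{i+1},v_i]$, with midpoint $m_i$ and upward unit normal
$n_i$. The negative horizontal half-axis, the edges $E_i$ and the ray $v_4+\R_+u_4$
form the graph of a convex $1$-Lipschitz function. Let $D$ be its open epigraph. It
satisfies (A) by convexity, and (B) with $l=(0,1)$. Within distance $\ell_i/2$ of
$m_i$ it coincides with a half-plane.

\emph{Step 2: elementary moves.} Fix a large integer $N$, and put $M=N^2$ and
$h=N^{-1/2}$. Assume for now that
\begin{equation}\label{eq:smallZ}
 |Z|\le\ell_M/100
\end{equation}
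throughout. In each of the following moves, only one of $g$ and $\lambda$ varies at
a time.
\begin{itemize}
\item A \emph{translation} uses $g$ to move $Y$ along a segment whose endpoints are
at distance at least $\ell_M/10$ from $\partial D$. By convexity neither solution
touches the boundary, so $Z$ is unchanged.
\item A \emph{press} on $E_i$, for $N\le i\le M$, translates $Y$ to
$m_i+\ell_in_i/10$. Then $g$ moves by $-\ell_in_i/5$, and afterwards by
$\ell_in_i/10$. Both solutions reach $E_i$, stop there, and are lifted again. Thus
$Z$ is replaced by $(Z\cdot u_i)u_i$, and $|Z|$ does not increase during the move.
\item A \emph{shear} by $\pm h$ translates $Y$ to $(0,N^{-8})$ and then changes
$\lambda$ linearly by $\pm h$. Both solutions stay inside $D$, and $Z$ is replaced
by $Z\pm h\mathsf SZ$.
\end{itemize}
All moves take place within distance $3N^{-8}$ of the origin. In each of them, the
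lengths of $g$, $K$ and $K'$ are $O(N^{-8})$.

\emph{Step 3: one stage.} An \emph{up-sweep} presses on $E_M,E_{M-1},\dots,E_N$ in
this order, and a \emph{down-sweep} does so in the reverse order. An up-sweep maps
$Z=zu_M$ to $szu_N$, and a down-sweep maps $zu_N$ to $szu_M$, where
\[
 s=\prod_{i=N}^{M-1}\cos(\varphi_i-\varphi_{i+1})\ge1-\frac1N .
\]
The bound follows from $\varphi_i-\varphi_{i+1}\le1/i$. A \emph{cycle} consists of a
shear by $h$, a down-sweep, a shear by $-h$ and an up-sweep. Put
$c_i=u_i\cdot\mathsf Su_i=\sin\varphi_i\cos\varphi_i$. A cycle maps $zu_N$ to
$\mu zu_N$, with
\[
 \mu=s^2(1+hc_N)(1-hc_M).
\]
Since $\varphi_M=\varphi_N/2$ and $h^2=1/N$, we have
$\log\mu=(1+o(1))\,h/(2\log N)$ as $N\to\infty$.

A \emph{stage} is an up-sweep followed by $n=\lceil\sqrt N(\log N)^3\rceil$ cycles.
For large $N$ it maps $zu_M$ to $Gzu_N$, where
\[
 G=s\mu^n\ge\exp\big((\log N)^2/3\big)\ge N^{21}.
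\]
Throughout the stage, $|Z|$ is at most four times its final value. The stage has
$O(N^3)$ moves, so the lengths of $g,K,K'$ in it are $O(N^{-5})$.

We run $g$ at unit speed and $\lambda$ at speed $(\log N)^4$. The duration of the
stage is then $O(N^{-5})+2nh(\log N)^{-4}=O(1/\log N)$. The path $\lambda$ vanishes
at both ends of the stage and takes values in $[0,h]$. Its $\alpha$-H\"older
seminorm on the stage is therefore at most
\begin{equation}\label{eq:holder}
 h^{1-\alpha}(\log N)^{4\alpha}.
\end{equation}

\emph{Step 4: concatenation.} Let stage $j$ have $N=N_j=2^{2^j}$ and gain $G_j$, for
$j\ge j_0$ with $j_0$ large. The durations are summable. We place the stages on an
interval $(0,T]$, with stage $j+1$ immediately before stage $j$. Since
$N_j^2=N_{j+1}$, stage $j+1$ ends at the point above $E_{N_{j+1}}$ where stage $j$
begins.

Prescribe $Z=z_ju_{N_j}$ at the end of stage $j$, where
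\[
 z_{j_0}=N_{j_0}^{-21},\qquad z_{j+1}=z_j/G_j .
\]
This is consistent with Step 3, and by induction $z_j\le N_j^{-21}$. In stage $j$ we
therefore have $|Z|\le4N_j^{-21}\le N_j^{-20}/100$, which is \eqref{eq:smallZ}.

As $t\downarrow0$, both $Y_t$ and $Y'_t$ tend to $0$. The path $g$ is Lipschitz, and
$K,K'$ have bounded variation. For each $\alpha<1$, the quantities
\eqref{eq:holder} are bounded in $j$. Since $\lambda$ vanishes between stages, it is
$\alpha$-H\"older on $[0,T]$. Both pairs solve the equation on $[t,T]$ for every
$t>0$, and letting $t\downarrow0$ shows that they solve \eqref{eq:counter}. They
differ at time $T$.
\end{proof}

\begin{remark}\label{rem:dense}
Cut off $\mathsf Sy$ outside a large ball, and give $X=(g,\lambda)$ its Young lift.
Since $\mathsf S^2=0$, the remainder \eqref{eq:rem} is
$\int_s^t\mathsf SK_{s,r}\,d\lambda_r=O(\kappa(s,t)|t-s|^\alpha)$. So both solutions
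are solutions in the sense of Definition \ref{def:sol}. The same example, restricted
to an arbitrarily short initial interval, still has two solutions. Uniqueness for
all drivers therefore cannot be restored by shortening the time horizon.
\end{remark}

\section{Comments and comparisons with existing literature}\label{sec:comments}

\subsection{Forward--backward comparison (Sections \ref{sec:det} and \ref{sec:stoch})}
Composition with a backward flow underlies the It\^o--Alekseev--Gr\"obner formula of
\cite{HHJM24} and the interpolation formula of \cite{DS22}. In \cite{DFJS26} it
becomes a pathwise statement about controlled fields. It is used there to prove a
rough Alekseev--Gr\"obner formula and uniqueness for rough transport equations, and
it is applied in telescoped form to recover the stochastic formula. We take from
that work the strategy of comparing an arbitrary path with a backward flow by
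deterministic expansions, with probability entering separately. Its theorems need
three spatial derivatives of the flow, so they do not apply to \eqref{eq:main} and
are not invoked here.

The principle that an almost Lipschitz stochastic flow and a superlinear local error
imply uniqueness for individual Brownian paths is not new. Davie \cite{Dav08} used
it for rough equations with coefficients of low regularity, and Shaposhnikov
\cite{Sha16} for equations with measurable drift. With reflection, the local error
of the scheme is not uniformly superlinear. The ingredient added here is the
summation of the one-sided estimate \eqref{eq:sk2} in Lemma \ref{lem:AG}. Working
with the flows of a scheme also lets us compare two different rough paths.

\subsection{Reflected rough equations (Sections \ref{sec:stoch} and \ref{sec:counter})}
Existence for \eqref{eq:main} and its connection with reflected SDEs go back to
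\cite{Aid15,Aid24}. The uniqueness results of \cite{DGHT19,ALP21} in the rough regime
are one-dimensional. The Young result of \cite{FS15} rests on Lipschitz continuity of
the Skorokhod map in $p$-variation. Theorem \ref{thm:counter} shows that its
conclusion does not extend to all convex domains.

The closest earlier work is \cite{Gas21}. Its Brownian uniqueness statement concerns
one linear equation in a half-plane, whereas Theorem \ref{thm:main} covers general
coefficients, domains and continuous semimartingales. Our counterexample borrows from
\cite{Gas21} the alternation between a linear flow and pushes against the boundary.
Rotation by many small projections is a familiar device in the study of products of
projections; see \cite{KoM14}. It is this device that allows drivers of almost
Lipschitz regularity.

\subsection{Approximation of reflected diffusions (Section \ref{sec:app})}
Wong--Zakai theorems for piecewise linear approximations of Brownian motion were
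proved by stochastic calculus in \cite{ES11,AS13,Zha14}. Corollary \ref{cor:limit}
asks only for convergence of the lifted noise. For piecewise linear approximations
we claim no improvement of the known rates.

\subsection{Limitations}
The null set in Theorem \ref{thm:main} is allowed to depend on $\sigma$ and on the
reflection. We have not optimized the exponent $\gamma$. Our results do not decide
almost sure uniqueness in general convex domains for fractional Brownian motion with
Hurst index above $1/2$.

\appendix

\section{A priori estimates and existence}\label{app:apriori}

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
Write $\omega=\omega_p$.

(1) Let $\omega(s,t)\le c_1<1$. For a solution, all times below range over
$\mathbb T=[s,t]$. For a scheme, they range over the finite set
$\mathbb T=(\pi\cap[s,t])\cup\{t\}$, and $R$ vanishes on consecutive points of
$\mathbb T$.

For $u\le v\le z$, Chen's relation gives
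\begin{align*}
 R_{u,z}-R_{u,v}-R_{v,z}
 ={}&\big(\sigma(Y_v)-\sigma(Y_u)\big)X_{v,z}-\sigma_2(Y_u)(X_{u,v}\otimes X_{v,z})\\
 &+\big(\sigma_2(Y_v)-\sigma_2(Y_u)\big)\XX_{v,z}.
\end{align*}
Moreover
$|Y_{u,v}-\sigma(Y_u)X_{u,v}|\le C\omega(u,v)^{2/p}+\kappa(u,v)+|R_{u,v}|$. Taylor's
formula and the Lipschitz bounds on $\sigma,\sigma_2$ yield
\begin{equation}\label{eq:deltaR}
 |R_{u,z}-R_{u,v}-R_{v,z}|\le C\omega(u,z)^{1/p}\big(\omega(u,z)^{2/p}+\kappa(u,z)+|R_{u,v}|\big).
\end{equation}

Decreasing $\theta$ if necessary, we may take $\theta\in(1,3/p]$. For a scheme take
$\theta=3/p$. Let $\varpi_*(u,z)$ be the supremum of $\sum|R|^{1/\theta}$ over
partitions of $[u,z]$ with points in $\mathbb T$. It is finite and superadditive,
and $|R|\le\varpi_*^\theta$.

Consider a partition of $[u,z]$ with $n$ interior points. By superadditivity there
is an interior point such that, between its two neighbours, each of
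$\omega,\kappa,\varpi_*$ is at most $6/n$ times its value on $[u,z]$. By
\eqref{eq:deltaR}, removing this point changes the sum of $R$ over the partition by
at most
\[
 Cn^{-3/p}\big(\omega^{3/p}+\omega^{1/p}\kappa+\omega^{1/p}\varpi_*^\theta\big)(u,z).
\]
Here we used $\theta+1/p\ge1+1/p\ge3/p$. Remove all interior points in turn. For a
solution, the initial sum tends to zero with the mesh. For a scheme, it is zero for
the finest partition. As $3/p>1$, we obtain
\[
 |R_{u,z}|\le C\big(\omega^{3/p}+\omega^{1/p}\kappa+\omega^{1/p}\varpi_*^\theta\big)(u,z).
\]
The $(1/\theta)$-th power of each of the three terms is superadditive. So the same
bound holds with $\varpi_*(u,z)^\theta$ on the left, with a constant independent of
$\theta$. If $c_1$ is small, the last term can be absorbed. This proves
\eqref{eq:ap1}.

It follows that $\sup_{r\in[s,u]}|w_{s,r}|\le C\omega(s,u)^{1/p}(1+\kappa(s,u))$ for
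every $u\in[s,t]$. As long as the left-hand side is at most $c_0$, \eqref{eq:sk1}
bounds $\kappa(s,u)$ by a constant. Hence the left-hand side is at most
$C\omega(s,u)^{1/p}$, which is less than $c_0$ if $c_1$ is small. By continuity this
holds up to $u=t$, and \eqref{eq:sk1} gives \eqref{eq:ap2}.

(2) Divide $[s_0,T]$ successively into maximal intervals with $\omega\le c_1$, using
only partition points in the case of a scheme. The union of two consecutive intervals
has $\omega>c_1$, so there are at most $1+2\omega(0,T)/c_1$ intervals. Apply
\eqref{eq:ap2} on each.

(3) Let $(Y^n,K^n)$ be the schemes. By \eqref{eq:ap2} and part (2), the paths
$Y^n,K^n$ and $\kappa^n(s_0,\cdot)$ are bounded and equicontinuous. Along a
subsequence they converge uniformly to $Y$, $K$ and a continuous nondecreasing
function $\bar\kappa$. By continuity of the Skorokhod map, $(Y,K)$ solves the
Skorokhod problem for $w=Y-K$. Passing to the limit in \eqref{eq:ap1} gives
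\[
 |R_{s,t}|\le C\big(\omega(s,t)+\bar\kappa_t-\bar\kappa_s\big)^{3/p}
\]
whenever $\omega(s,t)<c_1$. Since $R$ is bounded, this extends to all $s\le t$ with a
larger constant. Thus $(Y,K)$ is a solution.
\end{proof}

\end{document}
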